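\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathscr{A}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\QH}{QH^\bullet(X)}

\begin{document}
\title{Dehn twists of finite order and factors of quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a Lagrangian sphere in a closed symplectic manifold $X$. In two settings, we show that the Dehn twist $\tau_L$ has infinite order in $\pi_0\Symp(X)$ unless $L$ splits off a factor of quantum cohomology. In particular, every Dehn twist in a minimal symplectic four-manifold other than $S^2\times S^2$ has infinite order, provided that $b_1=0$ or the manifold is K\"ahler. For monotone $X$ of any dimension with minimal Chern number at least two, we show that a Floer-theoretically non-zero sphere with a twist of finite order split generates a summand of the Fukaya category.
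\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{The main results}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge4$ and $L\subset X$ be a Lagrangian sphere. We study the order of the Dehn twist $\tau_L$ in $\pi_0\Symp(X,\omega)$. For $n=2$ the square $\tau_L^2$ is smoothly isotopic to the identity. Seidel \cite{Se08} proved that it is nevertheless non-trivial when $X$ is minimal and irrational, $b_1=0$, and $b_2$ is not too small. His argument does not treat higher powers. Infinite order was obtained for manifolds with vanishing $c_1$ by means of gradings \cite{Se00,Se08}, and by Tonkonog \cite{To} for vanishing cycles in most hypersurfaces of Grassmannians. To our knowledge the order was unknown for general minimal four-manifolds, and even for an arbitrary Lagrangian sphere in a surface of general type.

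Our starting point is the automatic split-generation theorem of Sanda \cite{Sa} and Ganatra \cite{Ga}: a subcategory of the Fukaya category with perfect Mukai pairing splits off a factor of the quantum cohomology $\QH$. For example, Sanda shows that an even dimensional sphere satisfies $[L]^3=4\beta_L[L]$, and splits off two field factors if $\beta_L\ne0$ \cite[\S5.2]{Sa}. We show that a twist of finite order forces a splitting of this kind.

We say that a four-manifold $X$ is of \emph{Lefschetz type} if the cup product with $[\omega]$ is injective on $H^1(X;\R)$. This holds if $b_1=0$ or $X$ is K\"ahler. The terms ``rational'' and ``ruled'' include blow-ups, and homology classes are taken modulo torsion.

\begin{theorem}[Theorem \ref{four}]\label{introfour}
Let $X$ be a closed symplectic four-manifold of Lefschetz type which is neither rational nor ruled. Suppose that a product $\tau_{L_1}^{2m_1}\cdots\tau_{L_k}^{2m_k}$ with $m_i\in\Z$ is symplectically isotopic to the identity. Let $\delta$ be the class of a Lagrangian sphere, and assume that $\delta$ is not a difference of two exceptional classes. Then
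\[\sum_{i\,:\,[L_i]=\pm\delta}m_i=0 .\]
In particular, $\tau_L$ has infinite order unless $[L]$ is a difference of two exceptional classes.
\end{theorem}

The excluded spheres are exactly those with $\beta_L\neq0$ (Lemma \ref{dichotomy}). They have to be excluded: blowing up two nearby small balls of equal size produces a twist of order two.

\begin{theorem}[Theorem \ref{monotone}]\label{intromono}
Let $X$ be simply connected and monotone, with minimal Chern number at least two. Suppose that $HF^\bullet(L)\ne0$, which is automatic for even $n$, and that $\tau_L$ has finite order. Then there is an idempotent $e\neq0$ such that $L$ split generates $\Fuk(X)_e$. The algebra $\QH e$ is purely even. It is generated by one element if $n$ is odd, and by two elements if $n$ is even.
\end{theorem}

Sanda's argument uses a ring homomorphism $\q$, an adjoint module map $\p$, and a perfect pairing which is computed through $\p$. For Theorem \ref{intromono} these are the open-closed maps and the Mukai pairing, and we apply his argument directly. For Theorem \ref{introfour} we use a closed string argument, in which no Fukaya category appears. A relation between squared twists produces a Hamiltonian fibration over $S^2$. Restriction to a fibre and push-forward from it formally resemble $\q$ and $\p$, and there is a perfect pairing which counts sections.

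\begin{remark}
For K3 surfaces, statements like Theorem \ref{introfour} are due to Smirnov \cite{Smi} and Mu\~noz-Ech\'aniz \cite{ME}, who use Seiberg--Witten theory; see also Sheridan--Smith \cite{SS}. The idea of detecting a family by the $(-2)$-curve of a small resolution comes from Kronheimer \cite{Kr} and Seidel \cite{Se08}. Our vanishing theorem for such curves is a symplectic relative of Migliorini's theorem on smooth families of minimal surfaces \cite{Mi}. The principle that a trivial product of twists leads to split-generation is due to Seidel \cite{Se15}; see Smith \cite{Sm} and Evans--Lekili \cite{EL} for the monotone case. For exact manifolds see Keating \cite{Ke}.
\end{remark}

\subsection{Applications}
\begin{corollary}[Corollary \ref{minimal}]
In a closed minimal symplectic four-manifold of Lefschetz type other than $S^2\times S^2$, every Dehn twist has infinite order.
\end{corollary}

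We also show that the squared twists in a smooth surface of degree at least four in $\C P^3$ generate a group whose abelianization has infinite rank (Proposition \ref{surfaces}). In an even dimensional Fano complete intersection of index at least two, other than a quadric, every twist has infinite order (Proposition \ref{ci}).

We do not treat general rational or ruled four-manifolds, four-manifolds which are not of Lefschetz type, or non-monotone manifolds of dimension greater than four.

\subsection{Plan of the paper}
In \S\ref{secfuk} we collect the facts on Fukaya categories that we need, and in \S\ref{secmono} we prove Theorem \ref{intromono}. In \S\ref{secqh} we review the quantum cohomology of four-manifolds and of Hamiltonian fibrations. In \S\ref{secfour} we prove Theorem \ref{introfour}. Examples are given in \S\ref{secex}.

\section{Preliminaries on Fukaya categories}\label{secfuk}
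In \S\ref{secfuk} and \S\ref{secmono}, $X$ is simply connected and monotone, with minimal Chern number at least two. We write $\Fuk(X)$ for the $\Z/2\Z$-graded monotone Fukaya category over $\C$ of objects with vanishing disc potential \cite{Sh}. A Lagrangian sphere $L$ is monotone of minimal Maslov number at least four, so it defines an object. Let $\A$ be its endomorphism $A_\infty$ algebra. By Oh's spectral sequence, $HF^\bullet(L)$ is either zero or isomorphic to $H^\bullet(S^n)$ as a graded vector space. The second case holds if $n$ is even.

\subsection{Open-closed maps}
There are maps
\[\p:HH_\bullet(\A)\to QH^{\bullet+n}(X),\qquad \q:\QH\to HH^\bullet(\A)\]
with the following properties (\cite[\S2]{Sh}, \cite[Appendix B]{Ga}; see \cite{AFOOO} for general $X$).
\begin{enumerate}
\item $\q$ is a unital ring homomorphism and $\p$ is a $\QH$-module map.
\item $\p$ is adjoint to $\q$ under the duality $HH^\bullet(\A)\cong HH_\bullet(\A)[n]^\vee$.
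\item Up to sign, $\p$ takes the Mukai pairing to the Poincar\'e pairing.
\item For an idempotent $e$, let $\Fuk(X)_e$ consist of the objects on which $e$ acts as the identity. If $e\in\mathrm{Im}\,\p$, then $L$ split generates every object of $\Fuk(X)_e$.
\end{enumerate}

\begin{theorem}[\cite{Sa}, see also \cite{Ga}]\label{auto}
If $\A$ is smooth, then there is an idempotent $e$ such that $L$ split generates $\Fuk(X)_e$ and $\q$ restricts to a ring isomorphism $\QH e\cong HH^\bullet(\A)$.
\end{theorem}
\begin{proof}
We recall the argument. The Mukai pairing of a smooth proper algebra is perfect \cite{Shk}. By (2) and (3), $\q\circ\p$ is therefore bijective. Choose $c$ with $\q\p(c)=1$ and set $e=\p(c)$. Then $e*e=\p(\q(e)\cap c)=e$. The image of $\p$ is an ideal containing $e$, and $\q$ maps it bijectively to $HH^\bullet(\A)$. For $z$ in this ideal we have $\q(z-e*z)=0$, so $z=e*z$. Hence the ideal is $\QH e$. Now apply (4).
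\end{proof}

\subsection{Correspondences and Dehn twists}\label{corr}
Let $\D$ be the split-closed derived Fukaya category of Lagrangian correspondences from $X$ to itself \cite{MWW}. We suppress shifts from the notation. Let $\Delta$ be the diagonal and $\Gamma_j$ be the graph of $\tau_L^j$. We use three facts.
\begin{enumerate}
\item[(a)] $\QH$ acts centrally on $\D$ through the first factor, and this action identifies $\QH$ with $\mathrm{End}^\bullet(\Delta)$. A symplectomorphism of the second factor induces a $\QH$-linear autoequivalence. Hamiltonian isotopic branes are isomorphic.
\item[(b)] There is an exact triangle $L\times L\xrightarrow{v}\Delta\to\Gamma_1$ in $\D$ (\cite[\S7]{WW}; see also \cite{MW}).
\item[(c)] There is an exact functor $\mathbf M$ from $\D$ to the derived category of $\A$-bimodules such that $H^\bullet\mathbf M(K)=\mathrm{Hom}^\bullet(L\times L,K)$. It sends $\Delta$ to the diagonal bimodule and $L\times L$ to the free bimodule $\A\otimes\A$ (\cite{MWW}, \cite[\S7]{AS}).
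\end{enumerate}

\subsection{Two-dimensional $A_\infty$ algebras}
These algebras are studied in \cite{La}. We need only the following lemma.

\begin{lemma}\label{two}
Let $\A$ be a strictly unital minimal $A_\infty$ algebra over $\C$ with homogeneous basis $1,x$. If $HH^\bullet(\A)$ is finite dimensional, then it is purely even. It is generated by one element if $x$ is odd, and by two elements if $x$ is even.
\end{lemma}
\begin{proof}
Let $H$ be the underlying graded algebra. The length filtration on normalized cochains is complete, and gives a multiplicative spectral sequence with $E_2=HH^\bullet(H)$. If $H$ is semi-simple, then $E_2$ is the graded center of $H$, and we are done. Otherwise we can choose $x$ with $x^2=0$, and
\[E_2=\begin{cases}\C[y]\otimes\textstyle\bigwedge[x]& (x\text{ odd}),\\ \C[x,y,\theta]/(x^2,\,xy,\,x\theta,\,\theta^2)&(x\text{ even}).\end{cases}\]
In the first case $y$ is the cochain $x\mapsto1$. In the second case $y$ is the cochain $(x,x)\mapsto1$, and $\theta$ is the odd cochain $x\mapsto x$. In both cases the even classes of positive length are spanned by the powers of $y$.

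Since $HH^\bullet(\A)$ is finite dimensional, $\A$ is not formal. After a change of coordinates, the first non-zero higher product thus represents $cy^j$ with $c\neq0$. The first non-zero differential is the bracket with $cy^j$, and $[y,y]=0$. If $x$ is odd, then $[y,x]=\pm1$, and the next page is $\C[y]/(y^{j-1})$. If $x$ is even, then $[y,x]=0$ and $[y,\theta]=\pm2y$, and the next page is $\C[x,y]/(x^2,xy,y^j)$. These pages are purely even, so there are no further differentials. Lifts of their generators generate $HH^\bullet(\A)$.
\end{proof}

\section{Dehn twists and automatic split-generation}\label{secmono}
\begin{proposition}\label{smooth}
If $\tau_L$ has finite order, then $\A$ is smooth.
\end{proposition}
\begin{proof}
Suppose that $\tau_L^k$ is symplectically isotopic to the identity, with $k\ge1$. Since $X$ is simply connected, the isotopy is Hamiltonian and $\Gamma_k\cong\Delta$ up to shift. We apply $\mathrm{id}\times\tau_L^j$ to the triangle (b) of \S\ref{corr}. As $\tau_L(L)=L$, we get exact triangles $L\times L\to\Gamma_j\to\Gamma_{j+1}$. The composite
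\[y:\Delta\to\Gamma_1\to\dots\to\Gamma_k\cong\Delta\]
is a homogeneous element of $\QH$, and $y\circ v=0$. By the octahedral axiom, the cone of $y$ lies in the thick subcategory $\mathscr T$ generated by $L\times L$.

Let $e$ be a primitive idempotent of $\QH$. Since $\QH e$ is local, $ey$ is either nilpotent or invertible in it.

Suppose that $ey$ is nilpotent. The cone of $(ey)^N$ on $e\Delta$ is an iterated extension of the cone of $ey$, so it lies in $\mathscr T$. For large $N$ it contains $e\Delta$ as a summand. Hence $e\Delta\in\mathscr T$, and $\mathbf M(e\Delta)$ is a perfect bimodule.

Suppose that $ey$ is invertible. Then $ev=0$, so $e\Gamma_1\cong e\Delta\oplus e(L\times L)$. The object $e\Gamma_1$ is the image of $e\Delta$ under an autoequivalence. It therefore has a local endomorphism ring and is indecomposable. Hence $e(L\times L)=0$, and $\mathbf M(e\Delta)=0$.

The diagonal bimodule is the direct sum of the bimodules $\mathbf M(e\Delta)$, so it is perfect.
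\end{proof}

\begin{theorem}\label{monotone}
Suppose that $HF^\bullet(L)\neq0$ and that $\tau_L$ has finite order. Then there is an idempotent $e\ne0$ such that $L$ split generates $\Fuk(X)_e$ and $\QH e\cong HH^\bullet(\A)$. This algebra is purely even, and is generated by one element for odd $n$ and by two elements for even $n$.
\end{theorem}
\begin{proof}
Combine Proposition \ref{smooth} and Theorem \ref{auto}. The idempotent is non-zero because it acts as the identity on $HF^\bullet(L)$. Then apply Lemma \ref{two} to a minimal model of $\A$.
\end{proof}

\section{Preliminaries on quantum cohomology}\label{secqh}
In \S\ref{secqh} and \S\ref{secfour}, $X$ is a closed symplectic four-manifold which is neither rational nor ruled. We use only the even part of quantum cohomology, over the universal Novikov field $\Lambda$ with variable $T$. The Poincar\'e pairing is written $(\,,\,)$, and we identify $H_2(X;\R)$ with $H^2(X;\R)$. All manifolds below have dimension at most six, so they are semipositive and the Gromov--Witten theory of \cite{MS} applies.

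\subsection{Four-manifolds}
The manifold $X$ has finitely many exceptional classes $E_1,\dots,E_m$, and they are pairwise orthogonal \cite{Mc92}. By the theorems of Taubes \cite{Ta} and Liu \cite{Liu}, for generic $J$ every simple $J$-holomorphic sphere is an exceptional sphere (see \cite[\S1]{MS96}). Thus for $a,b\in H^2(X)$ we have
\begin{equation}\label{product}
a*b=a\cup b+\sum_i(a\cdot E_i)(b\cdot E_i)\,E_i\,T^{\omega(E_i)},\qquad a*\pt=0 .
\end{equation}
The same formula holds, with the same classes $E_i$, for any deformation $\omega'$ of $\omega$.

\begin{lemma}\label{dichotomy}
Let $\delta$ be the class of a Lagrangian sphere $L$. Exactly one of the following holds.
\begin{enumerate}
\item $\delta=E_i-E_j$ for some $i\ne j$, and $\delta*\delta*\delta=T^{2\omega(E_i)}\delta$.
\item $\delta\cdot E_i=0$ for all $i$, and $\delta*\delta*\delta=0$.
\end{enumerate}
In the second case there is $d\in H^2(X;\R)$ such that $d\cup d=0$, $d\cdot\delta\ne0$, and $d\cdot E_i=0$ for all $i$.
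\end{lemma}
\begin{proof}
We have $\delta\cdot\delta=-2$ and $\omega(\delta)=0$. Suppose that $\delta\cdot E_i\neq0$. The twist sends $E_i$ to $E_i+(E_i\cdot\delta)\delta$, which must be another exceptional class $E_j$. Squaring $(E_i\cdot\delta)\delta=E_j-E_i$ gives $E_i\cdot\delta=\pm1$, so $\delta$ is a difference of exceptional classes. The formulas for the cube follow from \eqref{product}.

In the second case set $h=[\omega]+\sum\omega(E_i)E_i$. This class is orthogonal to $\delta$ and to every $E_i$, and $h\cdot h>0$. Take $d=\delta+\sqrt{2/(h\cdot h)}\,h$.
\end{proof}

In case (1), the two field factors which $L$ splits off in \cite[\S5.2]{Sa} have the idempotents $\frac12(T^{-2\lambda}\delta*\delta\pm T^{-\lambda}\delta)$, where $\lambda=\omega(E_i)$.

\subsection{Hamiltonian fibrations}\label{ham}
Let $P\to S^2$ be a Hamiltonian fibration with fibre $i:(X,\omega')\hookrightarrow P$, and let $\Omega$ be a compatible symplectic form on $P$. Set $F=i_*1\in H^2(P)$. For $j\in\Z$, define
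\[\langle u,v,w\rangle_j=\sum_{F\cdot B=j}\GW^P_B(u,v,w)\,T^{\Omega(B)} .\]
Define the vertical product $*_0$ on $H^\bullet(P;\Lambda)$ by $(u*_0v,w)=\langle u,v,w\rangle_0$. We recall the following facts (\cite{Se97}, \cite{LMP}, \cite{Mc00}; see also \cite[\S11.4]{MS}).
\begin{enumerate}
\item $\langle\,,\,,\,\rangle_j=0$ for $j<0$.
\item $i^*$ is a ring homomorphism and its adjoint $i_*$ is a module map:
\[i^*(u*_0v)=i^*u*i^*v,\qquad u*_0i_*a=i_*(i^*u*a).\]
\item The pairing which counts sections is perfect. More precisely, there is an invertible element $\sigma\in\QH$, the Seidel element, such that
\[\langle i_*a,i_*b,F\rangle_1=(\sigma*a,b).\]
\end{enumerate}
The associativity relation of $P$ holds separately in each homology class. By (1), its part with $F\cdot B=1$ reads
\begin{equation}\label{wdvv}
\langle u*_0v,w,z\rangle_1+\langle u,v,w*_0z\rangle_1=\langle u*_0w,v,z\rangle_1+\langle u,w,v*_0z\rangle_1 .
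\end{equation}

\section{Dehn twists in dimension four}\label{secfour}
We call a class in $H^2(X;\R)$ \emph{generic} if it is injective on $H_2(X;\Z)$ modulo torsion. If $[\omega']$ is generic, then distinct classes $B$ with the same value of $F\cdot B$ have distinct $\Omega$-areas, because their difference comes from the fibre.

\subsection{A vanishing theorem}
\begin{proposition}\label{vanish}
Let $P\to S^2$ be a Hamiltonian fibration whose fibre $(X,\omega')$ has generic symplectic class. Let $D\in H^2(P;\R)$ and $d=i^*D$. Suppose that $d\cup d=0$ and that $d*c=d\cup c$ for all $c$. Then $\GW^P_A(D,D,D)=0$ for every class $A$ with $F\cdot A=0$.
\end{proposition}
\begin{proof}
We have $i^*(D*_0D)=d*d=0$. By the Wang sequence, $D*_0D=i_*\mu$ for some $\mu\in\QH$. Hence
\[\langle D,D,D\rangle_0=(i_*\mu,D)=(\mu,d).\]
By genericity, it suffices to show that $(\mu,d)=0$.

Let $c\in H^{\mathrm{even}}(X;\C)$ satisfy $d\cup c=0$. We apply \eqref{wdvv} to $(u,v,w,z)=(D,D,F,i_*c)$. By \S\ref{ham} (2),
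\[F*_0i_*c=0,\qquad D*_0F=i_*d,\qquad D*_0i_*c=i_*(d*c)=0 .\]
Together with \S\ref{ham} (3), this gives
\begin{equation}\label{key}
(\sigma*\mu,c)=\langle i_*d,i_*c,D\rangle_1 .
\end{equation}
On the other hand,
\[\langle i_*d,i_*c,F\rangle_1=(\sigma*d,c)=(\sigma,d*c)=0 .\]
By genericity, $\GW^P_B(i_*d,i_*c,F)=0$ for each $B$ with $F\cdot B=1$. The divisor axiom gives
\[\GW^P_B(i_*d,i_*c,D)=(D\cdot B)\,\GW^P_B(i_*d,i_*c,F)=0 .\]
So the right hand side of \eqref{key} vanishes.

Since $d*$ is the $\Lambda$-linear extension of $d\cup$, the classes $c$ above span the kernel of $d*$ over $\Lambda$. Thus $(\sigma*\mu,c)=0$ for every $c$ in this kernel. Because $\sigma$ is invertible and $d*d=0$, we may take $c=\sigma^{-1}*d$. We obtain $(\mu,d)=0$.
\end{proof}

\subsection{The fibration associated with a relation}
\begin{lemma}\label{extend}
Suppose that $X$ is of Lefschetz type and contains a Lagrangian sphere $L$. For every smooth fibre bundle $P\to S^2$ with fibre $X$, the restriction $H^2(P;\R)\to H^2(X;\R)$ is surjective.
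\end{lemma}
\begin{proof}
The image is the kernel of the Wang map $\partial:H^\bullet(X)\to H^{\bullet-1}(X)$, which is a derivation. Let $\delta=[L]$. Since $H^1(L)=0$, we have $\delta\cup H^1(X)=0$. Hence $-2\,\partial(\pt)=\partial(\delta\cup\delta)=2\,\delta\cup\partial\delta=0$. It follows that $2\,b\cup\partial b=\partial(b\cup b)=0$ for all $b\in H^2(X)$. For $b$ near $[\omega]$, the cup product with $b$ is injective on $H^1(X)$, so $\partial b=0$. By linearity, $\partial$ vanishes on $H^2(X)$.
\end{proof}

\begin{proposition}\label{bundle}
Suppose that $X$ is of Lefschetz type and that $\tau_{L_1}^{2m_1}\cdots\tau_{L_k}^{2m_k}$ is symplectically isotopic to the identity. Let $\delta$ be the class of a Lagrangian sphere. Then, after possibly changing the sign of $\delta$, there is a Hamiltonian fibration $P\to S^2$ with fibre $(X,\omega')$ such that $\omega'$ is a deformation of $\omega$, the class $[\omega']$ is generic, and
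\[\GW^P_{i_*\delta}(D,D,D)=(i^*D\cdot\delta)^3\sum_{l\,:\,[L_l]=\pm\delta}m_l\qquad\text{for all }D\in H^2(P;\R).\]
\end{proposition}
\begin{proof}
Repeating the spheres, we may assume that each $m_l=\pm1$. Fix a generic class $a\in H^2(X;\R)$, and choose the sign of $\delta$ so that $a\cdot\delta>0$.

\emph{Step 1: local models.} For each $l$ there is a Lefschetz fibration $Z_l$ over the disc with fibre $X$, one critical point, vanishing cycle $L_l$, and monodromy $\tau_{L_l}$ \cite[\S1.2]{Se03}. It carries a closed two-form which is symplectic on the smooth part of each fibre. Near the critical point this form is K\"ahler, and the projection is $t=x_1^2+x_2^2+x_3^2$.

Pull back by $t=u^2$. The total space acquires the ordinary double point $x_1^2+x_2^2+x_3^2=u^2$. Each of its two small resolutions $Z_l'$ is a smooth fibre bundle over the $u$-disc \cite{At}. The exceptional curve $C_l$ lies in the central fibre, where it has self-intersection $-2$, and its normal bundle in $Z'_l$ is $\mathcal O(-1)^{\oplus2}$. Its class is $\pm[L_l]$. The local involution $x_1\mapsto-x_1$ exchanges the two resolutions and reverses the orientation of the vanishing cycle, so both signs occur. We choose the resolution for which $a\cdot[C_l]>0$.

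The pulled-back two-form on $Z_l'$ is closed, and is fibrewise symplectic away from $C_l$. Its monodromy around the boundary is $\tau_{L_l}^2$.

\emph{Step 2: gluing.} By the assumed relation, there is a bundle with structure group $\Symp(X,\omega)$ over a sphere with $k$ holes whose boundary monodromies are the $\tau_{L_l}^{2m_l}$. Fill the $l$-th hole with $Z_l'$, reversing the orientation of the disc if $m_l=-1$. We obtain a smooth bundle $P\to S^2$ with a smooth family of closed forms $\omega_b$ on its fibres, all in the class $[\omega]$. Choose fibrewise almost complex structures $J_b$ which agree with the given complex structures near the $C_l$ and are tamed by $\omega_b$ away from the $C_l$. Then
\begin{equation}\label{semi}
\omega_b(\xi,J_b\xi)\ge0,
\end{equation}
with strict inequality for every non-zero vertical vector $\xi$ at a point outside $\bigcup C_l$.

\emph{Step 3: the symplectic form.} By Lemma \ref{extend}, there is a closed two-form $\eta$ on $P$ whose class restricts to $a$. A tubular neighbourhood of $C_l$ in $Z_l'$ is K\"ahler and retracts onto $C_l$, and $a\cdot[C_l]>0$. After adding an exact form, we may therefore assume that $\eta$ is a K\"ahler form of $Z'_l$ near each $C_l$. By \eqref{semi} and compactness, $\omega_b+\epsilon\eta$ tames $J_b$ on every fibre for all small $\epsilon>0$. All but countably many $\epsilon$ make $[\omega]+\epsilon a$ generic. Fix such an $\epsilon$, and let $\omega'$ be the resulting form on a fibre outside the discs. It is a deformation of $\omega$.

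The class $[\omega']$ extends to $P$ by Lemma \ref{extend}. Thurston's construction then gives a closed two-form $\Omega_0$ on $P$ which restricts to $\omega_b+\epsilon\eta$ on each fibre, so the fibration is Hamiltonian. Choose an almost complex structure $J$ on $P$ which extends the $J_b$ and makes the projection holomorphic. It is tamed by the sum $\Omega$ of $\Omega_0$ and the pull-back of a sufficiently large area form on $S^2$.

\emph{Step 4: the count.} A stable $J$-holomorphic sphere in the class $i_*\delta$ has degree zero over $S^2$, so it lies in a fibre. By Lemma \ref{extend}, its class in that fibre is $\delta$. Its $\omega_b$-area is thus zero. By \eqref{semi} its image is one of the curves $C_l$. Since $\delta\cdot\delta=[C_l]\cdot[C_l]=-2$, it has degree one onto $C_l$. So the moduli space consists exactly of the curves $C_l$ with $[C_l]=\delta$. As $a\cdot[C_l]$ and $a\cdot\delta$ are both positive, these are the curves with $[L_l]=\pm\delta$.

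Suppose that $C_l$ lies over $b\in S^2$. Its normal Cauchy--Riemann operator is triangular, with the standard operators on $\mathcal O(-2)$ and on $\mathcal O\otimes T_bS^2$ as diagonal terms. Its regularity and its sign are therefore determined by the connecting map
\[T_bS^2\to H^1(C_l,\mathcal O(-2))\cong\C ,\]
which depends only on the family $J_b$. For the complex structure of the $u$-disc this map is a complex linear isomorphism, since the normal bundle in $Z_l'$ is $\mathcal O(-1)^{\oplus2}$. It thus preserves orientation if $m_l=1$ and reverses it if $m_l=-1$. Hence $C_l$ is regular and counts with sign $m_l$. The formula follows from the divisor axiom.
\end{proof}

\subsection{The order of a Dehn twist}
\begin{theorem}\label{four}
Let $X$ be of Lefschetz type, and neither rational nor ruled. Suppose that $\tau_{L_1}^{2m_1}\cdots\tau_{L_k}^{2m_k}$ is symplectically isotopic to the identity. If $\delta$ is the class of a Lagrangian sphere and is not a difference of two exceptional classes, then $\sum_{[L_l]=\pm\delta}m_l=0$. In particular, the twist along a sphere in such a class has infinite order.
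\end{theorem}
\begin{proof}
Take $P$ as in Proposition \ref{bundle} and $d$ as in Lemma \ref{dichotomy}. Since $d$ is orthogonal to all exceptional classes, \eqref{product} gives $d*c=d\cup c$ in the quantum cohomology of $(X,\omega')$. By Lemma \ref{extend}, $d=i^*D$ for some $D$. Propositions \ref{vanish} and \ref{bundle} now give
\[(d\cdot\delta)^3\sum_{[L_l]=\pm\delta}m_l=0 ,\]
and $d\cdot\delta\ne0$. For the last statement, note that $\tau_L^m=1$ implies $\tau_L^{2m}=1$, and hence $m=0$.
\end{proof}

\begin{corollary}\label{minimal}
In a closed minimal symplectic four-manifold of Lefschetz type other than $S^2\times S^2$, every Dehn twist has infinite order.
\end{corollary}
\begin{proof}
If the manifold is neither rational nor ruled, apply Theorem \ref{four}. Otherwise it is $\C P^2$ or an $S^2$-bundle over a surface of positive genus. These have no spherical class of square $-2$, so they contain no Lagrangian sphere.
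\end{proof}

\section{Examples}\label{secex}
\subsection{Surfaces in $\C P^3$}
\begin{proposition}\label{surfaces}
Let $X\subset\C P^3$ be a smooth surface of degree at least four, with the Fubini--Study form. The subgroup $W\subset\pi_0\Symp(X)$ generated by all squared Dehn twists surjects onto a free abelian group of infinite rank.
\end{proposition}
\begin{proof}
The surface is minimal and simply connected, and is neither rational nor ruled. Let $R$ be the set of classes of Lagrangian spheres, taken up to sign. By Theorem \ref{four}, sending $\tau_L^2$ to the basis vector indexed by $[L]$ defines a surjection $W\to\bigoplus_R\Z$.

It remains to show that $R$ is infinite. The vanishing cycles of a Lefschetz pencil span the real primitive cohomology, and the group generated by their twists acts irreducibly on it and preserves $R$. If $R$ were finite, this group would act through a finite group and preserve a positive definite form. By irreducibility, the intersection form on primitive cohomology would be definite. But it contains classes of square $-2$, and it has a positive subspace of dimension $2p_g>0$.
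\end{proof}

\subsection{Complete intersections}
\begin{proposition}\label{ci}
Let $X$ be a smooth Fano complete intersection in projective space, of even complex dimension $n\geq4$ and index $N\ge2$. Suppose that $X$ is neither a linear space nor a quadric. Then the twist along every Lagrangian sphere in $X$ has infinite order.
\end{proposition}
\begin{proof}
We have $N\le n-1$. Let $h$ be the hyperplane class and $V$ be the primitive cohomology, so that $\dim V\ge3$. It is known (\cite{Be}, \cite{Gi}; see also \cite{Hu}) that, for some $c\neq0$,
\[\QH=\C[h]/(h^{n+1}-c\,h^{n+1-N})\oplus V,\]
that $h*V=0$, and that $V*V$ is spanned by $h^n-c\,h^{n-N}$. Hence the generalized $0$-eigenspace of $c_1*$ is a local factor
\[B=\C[h]/(h^{n+1-N})\oplus V\]
whose maximal ideal $\mathfrak m$ satisfies $\mathfrak m^2\subset(h)$. In particular $\dim\mathfrak m/\mathfrak m^2\ge3$.

Suppose that $\tau_L$ has finite order, and let $e$ be the idempotent of Theorem \ref{monotone}. As $L$ bounds no disc of Maslov index two, $c_1$ acts as zero on $HF^\bullet(L)$ \cite[\S2]{Sh}. The kernel of $HH^\bullet(\A)\to HF^\bullet(L)$ is nilpotent by the length filtration, so $c_1*e$ is nilpotent. Therefore $\QH e=B$. This contradicts Theorem \ref{monotone}, because $B$ cannot be generated by two elements.
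\end{proof}

\end{document}
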